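\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Mon}{\operatorname{Mon}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\begin{document}
\title[Rigidity of curves in $SL_2(\C)/\Gamma$]{On curves of higher genus
in $SL_2(\C)/\Gamma$, isomonodromy and rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
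\begin{abstract}
We prove that a $\pi_1$-injective compact holomorphic curve of genus at
least two in the quotient of $SL_2(\C)$ by a lattice is rigid up to
translation. Hence there are only countably many such curves up to
translation. For a compact quotient and large genus they form a countable
dense subset of the moduli space.

We also show that, in every genus, the monodromy map for holomorphic
$\slt$-systems is open and has discrete fibres over quasi-Fuchsian space.
\end{abstract}
\maketitle

\section{Introduction}
Let $G=SL_2(\C)$, let $\Gamma\subset G$ be a lattice and put $X=G/\Gamma$.
If $X$ is compact, it contains neither hypersurfaces nor rational curves
(\cite{HM},\cite{HW}). To describe its subvarieties therefore means to
describe its curves of positive genus.

Winkelmann \cite{Win} asked how many different elliptic curves lie in $X$.
His starting point was that there are only countably many, since each is an
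orbit of the centralizer of an element of $\Gamma$. At that time no curve of
genus $g\ge2$ was known. Biswas, Dumitrescu, Heller and Heller \cite{BDHH}
found the first example. Lin and Markovi\'c \cite{LM} then showed that such
curves are abundant: if $X$ is compact and $g$ is large, the Riemann surfaces
with a $\pi_1$-injective holomorphic map to $X$ are dense in the moduli space
$\mathcal M_g$.

These curves are not orbits, and so the step which was easy in genus one
becomes a problem. Are there only countably many of them, or do they move in
families?

We prove that they do not move. For every lattice $\Gamma$ and every $g\ge2$,
a $\pi_1$-injective curve of genus $g$ in $X$ has no deformations other than
its translates (thm.~\ref{thm-curves}). So the dense set found by Lin and
Markovi\'c is countable (cor.~\ref{cor-dense}). Some hypothesis is needed,
because ramified coverings of a fixed curve do move. We do not decide
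whether a generically injective curve which is not $\pi_1$-injective must be
rigid.

As Ghys observed (see \cite{CDHL}), a curve in $X$ is the same thing as a
holomorphic $\slt$-system with monodromy in $\Gamma$. Rigidity is thus a
statement about the fibres of the monodromy map, and this is the form in
which we prove it (thm.~\ref{thm-main}). Calsamiglia, Deroin, Heu and Loray
\cite{CDHL} showed that in genus two this map is a local isomorphism on the
irreducible systems, which gives rigidity in genus two. They also showed
that it is not a local isomorphism for $g\ge3$. It still is one at a generic
point, by work of Biswas and Dumitrescu \cite{BD} and of Markovi\'c and
To\v si\'c (see \cite{LM}), but this does not control a whole fibre. In fact,
for every $g\ge3$ some of the systems covered by our theorem have
non-trivial first order deformations (prop.~\ref{prop-ram}).

Our argument is therefore global. Suppose that $Z$ is a family of systems
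with constant monodromy $\rho$. We compare the size $a$ of a system with the
energy $E$ of the $\rho$-equivariant harmonic map to hyperbolic space.
A conservation law of Chern--Simons type shows that along $Z$ the size is at
least exponential in $E$. Next we pass to the Zariski closure of $Z$. It
carries an algebraic one-form which, seen from the character variety, is
constant along $Z$. A \L ojasiewicz inequality for this form shows that $a$
is at most polynomial in $E$. The two estimates are compatible only in a
small part of Teichm\"uller space, where their error terms dominate. On this
part there is a proper pluriharmonic function, and the maximum principle
finishes the proof.

The conservation law concerns a well-known functional. It is Donaldson's
functional \cite{D1}, in the form of the Wess--Zumino--Witten action of
hyperbolic space (\cite{Ga},\cite{GKR}), and lemma~\ref{lem-var} is an
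infinitesimal Polyakov--Wiegmann identity. The one-form is a primitive of
Goldman's symplectic form \cite{Go}, whose pull-back to the space of systems
is also used in \cite{LM}.

\section{Systems with constant monodromy}
\subsection{Announcement of theorem~\ref{thm-main}}
Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, with fundamental
group $\Pi$ and Teichm\"uller space $\cT$. We regard the Riemann surfaces
$C_t$, $t\in\cT$, as a smooth family of complex structures on $\Sigma$.

\begin{definition}
A {\em system} is a pair $x=(t,A)$, where $t\in\cT$ and $A$ is a holomorphic
one-form on $C_t$ with values in $\slt(\C)$. A {\em solution} is a map
$F:\tilde\Sigma\to G$ with $dF=FA$. Its {\em monodromy} $\rho:\Pi\to G$ is
given by $F(\gamma z)=\rho(\gamma)F(z)$.
\end{definition}

A line subbundle of degree zero in a trivial bundle is constant. Hence $\rho$
is reducible if and only if $A$ preserves a line in $\C^2$. Let $\cS$ be the
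complex manifold of irreducible systems, and let $\Mon$ be the holomorphic
map from $\cS$ to the character variety which sends $x$ to the class of
$\rho$.

The group $G$ acts on $\cS$ by conjugating $A$. This amounts to multiplying
$F$ on the right by a constant. If two solutions $F_1,F_2$ over the same $t$
have the same monodromy, then $F_1^{-1}F_2$ is holomorphic on $C_t$ and so is
constant. Thus $t$ and $\Mon(x)$ determine the $G$-orbit of $x$.

A discrete faithful representation $\rho$ is a {\em fibre} if its image in
$PSL_2(\C)$ is the fibre group of a closed hyperbolic $3$-manifold fibred
over the circle. It is a {\em virtual fibre} if this holds on a subgroup of
finite index.

\begin{theorem}\label{thm-main}
Let $\rho:\Pi\to G$ be discrete and faithful. Assume that $\rho$ is
geometrically finite or a virtual fibre.

Then every connected component of $\Mon^{-1}(\rho)$ is a single $G$-orbit.
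\end{theorem}

Pulling back to a finite unramified covering of $\Sigma$ embeds one
Teichm\"uller space into another. So we may and do assume that $\rho$ is
geometrically finite or a fibre.

We write $u\ll v$ if $u\le cv$ for a constant $c$. The letter $k$ stands for a
positive constant which may grow from line to line. Constants may depend on
$\rho$ and on objects fixed once and for all, but never on the point of $\cT$
or $\cS$ under consideration.

\subsection{A fact from o-minimal geometry}
{\em Definable} means globally subanalytic, that is, definable in
$\R_{an}$. Semialgebraic sets and maps are definable. We use the following
standard facts, for which see \cite{DM}. Definable choice holds. A definable
function on a half-line is eventually analytic and monotone, and is
eventually bounded by a power of the variable. In particular, a bounded
definable arc converges, and its tail has finite length.

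\begin{lemma}\label{lem-loj}
Let $u$ and $v\ge2$ be definable functions on a definable set. If $u$ is
bounded above on each of the sets $\{v\le L\}$, then $u\le v^k$ for some $k$.
\end{lemma}
\begin{proof}
The function $L\mapsto\sup_{v\le L}u$ is definable and non-decreasing, hence
polynomially bounded.
\end{proof}

\subsection{Degenerating curves}
Let $\cB$ be the moduli space of curves of genus $g$ with a level $3$
structure. It is a smooth quasi-projective variety, covered by $\cT$. The
universal curve extends to a family of stable curves over a projective
compactification $\bar\cB$ (\cite{dJ}, 2.24). The manifold $\cS$ covers the
algebraic variety $\cS_\cB$ of irreducible systems over $\cB$.

Fix a continuous semialgebraic Hermitian metric on the relative dualizing
sheaf of the stable family. It gives a conformal metric on each smooth fibre
$C_b$. Lengths, areas and the norm $\|\cdot\|_\infty$ refer to this metric.
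Fix also a continuous proper semialgebraic function $N:\cB\to[2,\infty)$.
We regard $N$ as a function on $\cT$, too.

\begin{lemma}\label{lem-curves}
\begin{enumerate}
\item Each point $p\in C_b$ is the centre of an injective holomorphic chart
$\phi_p:\Delta\to C_b$, defined on the unit disc and depending definably on
$p$, in which the metric is uniformly comparable to the Euclidean one.
\item $\area(C_b)\ll\log N$.
\item $C_b$ contains an essential annulus of modulus $\gg\log N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cover the total space of the stable family by finitely many open sets, each
relatively compact in a coordinate patch of one of two kinds. A patch of the
first kind is the product of a $z$-disc and an open set of $\bar\cB$. There
the dualizing sheaf is generated by $dz$, and we use the chart
$z=z(p)+c\zeta$ with a small constant $c$. A patch of the second kind has the
form $\{zw=\tau(b),\ |z|<1,\ |w|<1\}$. There the sheaf is generated by
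$dz/z$, and we use $z=z(p)e^{c\zeta}$. This proves (1).

A patch of the second kind meets $C_b$ in an essential annulus whose modulus
and area are comparable to $\log(1/|\tau(b)|)$. Near a boundary point of
$\bar\cB$, the product of the functions $\tau$ belonging to its nodes
vanishes exactly on $\bar\cB\setminus\cB$. By lemma~\ref{lem-loj},
$1+\sum\log(1/|\tau|)$ is comparable to $\log N$ there. This gives (2) and
(3) near the boundary. Elsewhere they follow by compactness.
\end{proof}

From now on, an integral of a density written in a local coordinate $z$ is
taken over the whole curve with respect to $i\,dz\wedge d\bar z$.

\begin{lemma}\label{lem-level}
Let $u$ be a smooth real function on $C_b$ with $\int|u_{z\bar z}|\ll1$, and
let $0<\eta\le1$. If both $\{u\le\lambda_1\}$ and $\{u\ge\lambda_2\}$ have
area at least $\eta$, then $\lambda_2-\lambda_1\ll\log(N/\eta)$.
\end{lemma}
\begin{proof}
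Let $v_0=\area(C_b)$. A smooth open subset of area $v$ and boundary length
$\ell$ satisfies $\ell^2\gg\min(v,v_0-v,1)$. Indeed, if $\ell$ is small, every
boundary component bounds a disc in one of our charts. These discs have total
area $\ll\ell^2$, and the complement of their union is connected.

Put $v(\lambda)=\area\{u<\lambda\}$. At a regular value, Stokes' theorem
gives $\int_{u=\lambda}|\nabla u|\ll1$. By the coarea formula and the
Cauchy--Schwarz inequality, $v'(\lambda)\gg\min(v,v_0-v,1)$. So, assuming
$\lambda_1<\lambda_2$,
\[
\lambda_2-\lambda_1\ll\int_\eta^{v_0-\eta}\frac{dv}{\min(v,v_0-v,1)}
\le v_0+2\log\frac1\eta .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem-zeros}
Let $0<\delta\le1$, and let $W$ be a holomorphic one-form on $C_b$ without
zeros within distance $\delta$ of $p$. Then
$\|W\|_\infty\le(N/\delta)^k|W(p)|$.
\end{lemma}
\begin{proof}
We may replace the hypothesis by the definable condition that $W$ has no zero
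in $\phi_p(c\delta\Delta)$, for a small constant $c$. If $N/\delta$ is
bounded, so is $\|W\|_\infty/|W(p)|$, by compactness and Hurwitz's theorem.
Now apply lemma~\ref{lem-loj}.
\end{proof}

\subsection{Harmonic maps}
We realize hyperbolic $3$-space $\Hy$ as the set of positive Hermitian
$2\times2$ matrices of determinant one, with $h\in G$ acting by
$H\mapsto (h^\dagger)^{-1}Hh^{-1}$. Each such matrix is uniquely of the form
\begin{equation}\label{eq-T}
T^\dagger T,\qquad
T=\begin{pmatrix}e^{u/2}&e^{u/2}n\\0&e^{-u/2}\end{pmatrix},
\quad u\in\R,\ n\in\C .
\end{equation}
The metric is $du^2+e^{2u}|dn|^2$. Put
$\beta_0=\frac i2e^{2u}dn\wedge d\bar n$. Then $\nu=d\beta_0$ is a constant
multiple of the volume form, hence $G$-invariant.

Let $M=\rho(\Pi)\backslash\Hy$. This manifold is homotopy equivalent to
$\Sigma$. Let $M_0$ be its convex core, fix $o\in M_0$ and put
$r=1+\operatorname{dist}(o,\cdot)$. A point of $\Hy$ is a Hermitian norm on
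$\C^2$, so the flat bundle $\ad\rho$ over $M$ carries a natural norm.

\begin{lemma}\label{lem-forms}
There are two-forms $\beta$ and $\kappa$ on $M$ with $d\beta=\nu$,
$d\kappa=0$ and $\int_\Sigma\kappa=1$, such that $|\beta|\ll r$ and
$|\kappa|\ll1$ on $M_0$. Every class in $H^1(M,\ad\rho)$ contains a closed
form $\alpha$ with $|\alpha|\le e^{kr}$ on $M_0$.
\end{lemma}
\begin{proof}
Let $\rho$ be geometrically finite. Outside a compact set, $M_0$ lies in
finitely many cusps of rank one. Each is the quotient of a horoball
$\{u<u_0\}$ by $n\mapsto n+1$, and $\Im n$ is bounded on $M_0$. A cusp
retracts to a circle by the map $\Re n$. So, after changing the forms by
exact ones, we may assume that deep in each cusp $\beta=\beta_0$, $\kappa=0$,
and $\alpha$ is pulled back from the circle. The bounds follow.

Now let $\rho$ be a fibre. Then $M$ is an infinite cyclic covering of a closed
manifold $M'$, and $\ad\rho$ descends to $M'$. Let $\tau$ generate the deck
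group, and let $q:M\to\R$ lift the fibration, with $q\circ\tau=q+1$. Take
$\kappa$ from $M'$. Since $dq\wedge\kappa$ spans $H^3(M',\R)$, we have
$\nu=c\,dq\wedge\kappa+d\beta_1$ on $M'$. Put $\beta=cq\kappa+\beta_1$.

Let $\alpha$ be a column of closed forms representing a basis of
$H^1(M,\ad\rho)$. Then $\tau^*\alpha=\Lambda\alpha+d\psi$ for a constant
invertible matrix $\Lambda$. Write $\psi=\psi_++\psi_-$, with $\psi_+$
supported in $\{q\ge0\}$ and $\psi_-$ in $\{q\le1\}$. The locally finite sum
\[
\chi=\sum_{j\ge0}\Lambda^{-j-1}(\tau^*)^j\psi_-
-\sum_{j\ge1}\Lambda^{j-1}(\tau^*)^{-j}\psi_+
\]
satisfies $\tau^*\chi-\Lambda\chi=-\psi$. Hence $\tau^*$ multiplies
$\alpha+d\chi$ by $\Lambda$, and this form grows at most exponentially.
\end{proof}

For each $t\in\cT$ there is a unique $\rho$-equivariant harmonic map
$H_t:\tilde C_t\to\Hy$ (\cite{D2},\cite{Co}). It depends smoothly on $t$
(\cite{EL}) and descends to a map $f_t:C_t\to M_0$. We define
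\begin{gather*}
E(t)=\frac12\int_{C_t}|df_t|^2\,d\!\area,\qquad
V(t)=\int_{C_t}f_t^*\beta,\\
R(t)=\max_{C_t}\,r\circ f_t,\qquad Q=N(2+E)e^R .
\end{gather*}

The next lemma collects standard estimates; compare \cite{Mi}.

\begin{lemma}\label{lem-harm}
We have $|df_t|^2\ll E$ and $\diam f_t(C_t)\ll\sqrt{E\log N}$. The area of
$f_t$, counted with multiplicity, satisfies $1\ll\area(f_t)\le4\pi(g-1)$.
Moreover $|V|\ll R$.
\end{lemma}
\begin{proof}
In a chart the Euclidean energy density is subharmonic. So on
$\phi_p(\frac12\Delta)$ we have $|df_t|^2\ll E_p$, where $E_p$ is the energy
on $\phi_p(\Delta)$. Cover $C_t$ by $\ll\log N$ discs
$\phi_p(\frac12\Delta)$ such that the discs $\phi_p(\Delta)$ have bounded
overlap. The diameter of the image is then
$\ll\sum\sqrt{E_p}\ll\sqrt{E\log N}$.

Give $C_t$ its hyperbolic metric multiplied by $\epsilon$. The graph of $f_t$
in $M\times C_t$ is a harmonic immersion. Each component of its second
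fundamental form is trace-free for a positive definite metric, and so has
non-positive determinant. Let $\omega$ and $\omega_\epsilon$ be the area
densities of $f_t$ and of the graph. By the Gauss equation the graph has
curvature at most $-(\omega/\omega_\epsilon)^2$. The Gauss--Bonnet theorem
gives $\int\omega^2/\omega_\epsilon\le4\pi(g-1)$. Letting $\epsilon\to0$ we
get the upper bound for the area. The remaining assertions follow from
lemma~\ref{lem-forms}, since $\int f_t^*\kappa=1$.
\end{proof}

\subsection{A conservation law}
In this subsection the monodromy is arbitrary and is allowed to vary. A dot
denotes the derivative along a smooth path. The complex structure then
changes by an infinitesimal Beltrami differential $\mu$. In local formulas we
identify $A$ with its coefficient of $dz$.

Since $\dot A^{0,1}=\mu A\,d\bar z$, we may define a one-form on $\cS$ by
\[
\theta(\dot x)=i\int_\Sigma\tr(A\wedge\dot A)=\int\mu\tr A^2 .
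\]
Up to a constant factor, $\theta$ is the pull-back of the tautological form
of $T^*\cB$ under $A\mapsto\tr A^2$. So it comes from an algebraic one-form on
$\cS_\cB$.

\begin{lemma}\label{lem-theta}
The kernel of $d\Mon$ is the kernel of a homomorphism of algebraic vector
bundles on $\cS_\cB$. If $\dot x$ lies in this kernel, then
$\theta(\dot x)=0$ and $d\theta(\dot x,\cdot)=0$.
\end{lemma}
\begin{proof}
The first assertion is the algebraicity of isomonodromy (\cite{Si}, \S8).
Explicitly, trivialize a first order deformation of the curve over two affine
open sets which cover it. The trivializations differ by a vector field $v$.
The two derivatives of $A$, together with $A(v)$, form a \v Cech--de Rham
cocycle for the connection $d_A=d+\ad A$. Its class depends algebraically on
$(x,\dot x)$, and corresponds to $d\Mon(\dot x)$ under the comparison
isomorphism.

If this class vanishes, then $\dot A=d_A\xi$ for a smooth $\slt$-valued
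function $\xi$ on $\Sigma$. We have
$d\theta(\dot x,\dot x_1)=2i\int_\Sigma\tr(\dot A\wedge\dot A_1)$, and both
$A$ and $\dot A_1$ are $d_A$-closed. Now use Stokes' theorem.
\end{proof}

For a smooth map $K:C_t\to\Hy$ with coordinates $u,n$ we put
\[
P(K)=\int|u_z|^2+e^{2u}|n_{\bar z}|^2 .
\]
This is the energy of $K$ minus $\int_\Sigma K^*\beta_0$. Since $d\beta_0$ is
invariant and $H^2(\Hy,\R)=0$, it is unchanged when $K$ is moved by an element
of $G$.

Let $J_K=K^{-1}K_z$ and $\Theta_K=\partial_{\bar z}J_K$. With $T$ as in
(\ref{eq-T}), a direct calculation gives
\begin{equation}\label{eq-J}
TJ_KT^{-1}=\begin{pmatrix}u_z&e^un_z\\ e^u\overline{n_{\bar z}}&-u_z
\end{pmatrix}.
\end{equation}
The matrix $T\Theta_KT^{-1}$ is Hermitian and trace-free, with first row
\begin{equation}\label{eq-Theta}
\bigl(u_{z\bar z}-e^{2u}|n_{\bar z}|^2,\ \ e^{-u}(e^{2u}n_{\bar z})_z\bigr).
\end{equation}
Differentiating $P$ and integrating by parts, we obtain
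\begin{equation}\label{eq-dP}
\dot P=-\int\tr(K^{-1}\dot K\,\Theta_K)-\Re\int\mu\tr J_K^2 .
\end{equation}
The last term is the usual variation of the energy with the complex
structure.

\begin{lemma}\label{lem-var}
Consider a smooth path $x$ in $\cS$, with solutions $F$, monodromies $\rho$,
and $\rho$-equivariant maps $H:\tilde\Sigma\to\Hy$, all varying smoothly. Put
$K=F^\dagger HF$, which is a map $\Sigma\to\Hy$. Let
$\chi:\tilde\Sigma\to\slt(\C)$ be smooth with
\begin{equation}\label{eq-chi}
\chi(\gamma z)=\rho(\gamma)\chi(z)\rho(\gamma)^{-1}
+\dot\rho(\gamma)\rho(\gamma)^{-1}.
\end{equation}
Then the derivative of $P=P(K)$ satisfies
\begin{align*}
\dot P+\Re\,\theta(\dot x)={}&
-\int\tr\bigl(H^{-1}(\dot H+\chi^\dagger H+H\chi)\Theta_H\bigr)\\
&-\Re\int\bigl(\mu\tr J_H^2+2\tr(\chi_{\bar z}J_H)\bigr).
\end{align*}
\end{lemma}
\begin{proof}
The function $\xi=F^{-1}(\dot F-\chi F)$ is defined on $\Sigma$. Since $F$
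stays holomorphic, $\dot F_{\bar z}=\mu FA$. Hence
$\xi_{\bar z}=\mu A-F^{-1}\chi_{\bar z}F$. Put $I=F^{-1}J_HF$. Then
\[
J_K=I+A,\qquad \Theta_K=I_{\bar z}=F^{-1}\Theta_HF,
\]
and
\[
\dot K=F^\dagger(\dot H+\chi^\dagger H+H\chi)F+\xi^\dagger K+K\xi .
\]
The terms containing $\xi$ contribute to (\ref{eq-dP}) the amount
\[
-2\Re\int\tr(\xi I_{\bar z})=2\Re\int\tr(\xi_{\bar z}I)
=2\Re\int\bigl(\mu\tr(AI)-\tr(\chi_{\bar z}J_H)\bigr).
\]
Since $\tr J_K^2=\tr J_H^2+2\tr(AI)+\tr A^2$, the terms with $\tr(AI)$ cancel.
\end{proof}

Return for a moment to the representation $\rho$ of the theorem. For
$x=(t,A)\in\Mon^{-1}(\rho)$ we always take a solution $F$ with monodromy
exactly $\rho$. It is unique up to sign. We write $P(x)=P(F^\dagger H_tF)$.
This is a continuous $G$-invariant function.

\begin{corollary}\label{cor-cons}
The function $P-E+V$ is constant on every irreducible component of
$\Mon^{-1}(\rho)$.
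\end{corollary}
\begin{proof}
Along a path in the regular locus we have $\theta(\dot x)=0$, and we may take
$\chi=0$. The right-hand side in lemma~\ref{lem-var} is then the expression
(\ref{eq-dP}) with $H_t$ in place of $K$. But (\ref{eq-dP}) is the first
variation of the energy minus the integral of a primitive of $\nu$. This
statement is local and does not depend on the primitive. Applied to $f_t$ and
$\beta$, it gives $\dot P=\dot E-\dot V$.
\end{proof}

\begin{lemma}\label{lem-compact}
Let $F_j$ be solutions of systems over $t_j$ with monodromies $\rho_j$, and
let $H_j$ be $\rho_j$-equivariant maps to $\Hy$. Assume that $t_j$ and
$\rho_j$ converge, that $H_j$ converges smoothly on compact sets, and that
$P(F_j^\dagger H_jF_j)$ is bounded.

Then, after multiplying the $F_j$ on the right by elements of $G$, a
subsequence converges locally uniformly.
\end{lemma}
\begin{proof}
We arrange that the two columns of $F_j$ are orthogonal in $L^2(\Sigma,H_j)$
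and have the same norm $\lambda_j$. By Montel's theorem, the columns of
$F_j/\lambda_j$ converge along a subsequence to equivariant holomorphic maps
$y_1,y_2$. These are orthonormal, and $\det(y_1,y_2)=\lim\lambda_j^{-2}$. If
this limit is not zero, we are done.

Otherwise $y_2=hy_1$ for a non-constant meromorphic function $h$ on the limit
curve. Then $y_1$ vanishes at a pole of $h$, so the logarithm of its norm has
infinite Dirichlet integral. On the other hand, the coordinate $u$ of
$F_j^\dagger H_jF_j$ is twice the logarithm of the norm of the first column
of $F_j$, and $\int|u_z|^2\le P$. This contradicts Fatou's lemma.
\end{proof}

\subsection{Wronskians}
We measure the size of a system in two ways. The first is the $G$-invariant
function
\[
a(x)=2+\inf_{h\in G}\|h^{-1}Ah\|_\infty .
\]
For the second, let $y$ be the first column of $F$ and put
\[
W=\det(y,y')=A_{21},\qquad U=\det(y',y'') .
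\]
Here $W$ is a holomorphic one-form, non-zero by irreducibility, and $U$ is a
holomorphic cubic differential. Both are polynomials in $A$ and $A'$. We
obtain a morphism
\[
\Psi:\cS_\cB\to\cW,\qquad (b,A)\mapsto(b,W,U),
\]
where $\cW$ is the smooth variety of all such triples with $W\ne0$. The
function
\[
D=N+\|W\|_\infty+\|W\|_\infty^{-1}+\|U\|_\infty
\]
is proper on $\cW$. We write $D(x)$ for $D(\Psi(x))$. Both $a$ and $D$ are
semialgebraic. We fix a continuous semialgebraic norm on the tangent bundle
of $\cW$.

The point $\Psi(x)$ determines the monodromy. Indeed, the meromorphic matrix
$\Phi=(y,\,y'/W)$ has determinant one, has the same monodromy as $F$, and
satisfies
\begin{equation}\label{eq-B}
d\Phi=\Phi B,\qquad B=\begin{pmatrix}0&-U/W^2\\W&0\end{pmatrix}.
\end{equation}

In the rest of this subsection $x=(t,A)$ lies in $\Mon^{-1}(\rho)$, and norms
of vectors are taken with respect to $H=H_t$. We call $x$ {\em normalized} if
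$\max|y|=1$. Every $G$-orbit contains normalized systems.

Put $\epsilon=(2+E)^{-1/2}$. By lemma~\ref{lem-harm}, the norm $H$ varies by a
bounded factor on discs of radius $\ll\epsilon$. So for normalized $x$ the
Cauchy estimates give, at the centre of each chart $\phi_p$,
\begin{equation}\label{eq-cauchy}
|y'|\ll\epsilon^{-1},\qquad |y''|\ll\epsilon^{-2}.
\end{equation}

\begin{lemma}\label{lem-wronski}
If $x$ is normalized, then $D(x)\le Q^k$. For all $x\in\Mon^{-1}(\rho)$ we
have $P(x)\ll\log(a(x)Q)$.
\end{lemma}
\begin{proof}
Let $K=F^\dagger HF=T^\dagger T$, so that $u=\log|y|^2$. Let $j=(j_{lm})$ be
the matrix of $J_H$ in the orthonormal frame $FT^{-1}$. Harmonicity of $H$
means that the matrix of $\Theta_H$ in this frame is $\frac12[j,j^\dagger]$.
The norm of this commutator is a constant multiple of the area density of
$f_t$.

Put $w=e^{-u}W$. From $J_K=F^{-1}J_HF+A$ and (\ref{eq-J}) we get
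$e^u\overline{n_{\bar z}}=j_{21}+w$. So (\ref{eq-Theta}) gives
\begin{equation}\label{eq-u}
u_{z\bar z}=|j_{21}+w|^2+\tfrac12\bigl(|j_{12}|^2-|j_{21}|^2\bigr).
\end{equation}
The last term is an entry of the commutator. By lemma~\ref{lem-harm} it is
bounded in $L^1$. As $\int u_{z\bar z}=0$, it follows that
\begin{equation}\label{eq-mass}
\int e^{2u}|n_{\bar z}|^2\ll1,\qquad \int|u_{z\bar z}|\ll1 .
\end{equation}
Integrating (\ref{eq-u}) also gives two inequalities between $L^2$-norms:
\[
\|j_{12}\|_2\le\|j_{21}\|_2,\qquad
\|j_{21}+w\|_2\le\tfrac1{\sqrt2}\|j_{21}\|_2 .
\]
The commutator is $\ll|j|(|j_{12}|+|j_{21}|)$. Therefore
$1\ll\area(f_t)\ll\sqrt E\,\|j_{21}\|_2$, and so $\|j_{21}\|_2\gg\epsilon$.

Now let $x$ be normalized. By (\ref{eq-cauchy}), the set $\{u\ge-1\}$ has area
$\gg\epsilon^2$. Let $\eta=c\epsilon^4$ with a small constant $c$. By
lemma~\ref{lem-level} there is a positive $\lambda\ll\log Q$ such that
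$\Omega=\{u\le-\lambda\}$ has area less than $\eta$. Splitting the curve into
$\Omega$ and its complement, we find
\begin{align*}
\epsilon\ll\Bigl(1-\frac1{\sqrt2}\Bigr)\|j_{21}\|_2
&\le\|j_{21}\|_{L^2(\Omega)}+\|w\|_{L^2(C_t\setminus\Omega)}\\
&\ll\sqrt c\,\epsilon+e^\lambda\|W\|_\infty\sqrt{\log N}.
\end{align*}
The implied constants in this display do not depend on $c$. For small $c$ we
obtain $\|W\|_\infty\ge Q^{-k}$. The upper bounds for $W$ and $U$ follow from
(\ref{eq-cauchy}). This proves the first assertion.

For arbitrary $x$, let $\Lambda$ be the maximum of $|Fv|$ over the curve and
over all standard unit vectors $v\in\C^2$, and choose $v$ attaining it. Then
$Fv/\Lambda$ is the first column of the solution of a normalized system. Its
Wronskian is $\det(v,Av)/\Lambda^2$. Hence $\Lambda^2\le Q^k\|A\|_\infty$.
Since $\det F=1$, we have $|u|\le2\log\Lambda$. By (\ref{eq-mass}),
\[
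P(x)=-\int u\,u_{z\bar z}+\int e^{2u}|n_{\bar z}|^2\ll1+\log\Lambda .
\]
Taking the infimum over the $G$-orbit finishes the proof.
\end{proof}

The tangent space of the character variety at $\rho$ is
$H^1(\Sigma,\ad\rho)=H^1(M,\ad\rho)$. It carries the non-degenerate pairing
$\langle\alpha_1,\alpha_2\rangle=\int_\Sigma\tr(\alpha_1\wedge\alpha_2)$. If
$\chi$ satisfies (\ref{eq-chi}), then $d\chi$ represents $d\Mon(\dot x)$.

\begin{lemma}\label{lem-dmon}
Fix $\alpha\in H^1(M,\ad\rho)$. For all normalized $x\in\Mon^{-1}(\rho)$ and
all $\dot x\in T_x\cS$,
\[
|\langle d\Mon(\dot x),\alpha\rangle|\le Q^k\,|d\Psi(\dot x)| .
\]
\end{lemma}
\begin{proof}
Represent $\alpha$ as in lemma~\ref{lem-forms}, so that $|f_t^*\alpha|\le Q^k$.
We first remove this form from a neighbourhood of the zeros of $W$.

Let $l$ be a large constant. There are a radius $\delta$, comparable to a small
constant multiple of $\epsilon$, and points $p_i$, such that the balls of
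radius $\delta$ about the $p_i$ contain all zeros of $W$, while the balls of
radius $l\delta$ are disjoint. To find them, start with all the zeros as
centres. Whenever two centres are within $2l\delta$, discard one and multiply
$\delta$ by $2l+1$. This stops after fewer than $2g$ steps.

Between the balls of radii $3\delta$ and $l\delta$ about $p_i$ there is a round
disc of the chart $\phi_{p_i}$. On it $H$ varies by a bounded factor, so
$f_t^*\alpha$ has a primitive of norm at most $Q^k$. Multiply these primitives
by cut-off functions and subtract their differentials. We get a closed form
$\alpha'$, cohomologous to $f_t^*\alpha$, with $|\alpha'|\le Q^k$, which
vanishes on the balls of radius $2\delta$ about the $p_i$.

On the support of $\alpha'$ we have $|W|\ge Q^{-k}$, by
lemmas~\ref{lem-zeros} and~\ref{lem-wronski}. By (\ref{eq-cauchy}), $\Phi$ and
$\Phi^{-1}$ have norm at most $Q^k$ there, as maps between the standard norm
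and $H$.

To differentiate, identify nearby curves by a fixed smooth semialgebraic
horizontal distribution on the universal curve, for instance the orthogonal
complement of the fibres for a Fubini--Study metric. Then $\dot B(p)$ is a
linear function of $d\Psi(\dot x)$. Its coefficients are continuous and
semialgebraic in $(b,W,U,p)$, as long as $W(p)\ne0$. By lemma~\ref{lem-loj},
\[
|\dot B(p)|\le\bigl(D+|W(p)|^{-1}\bigr)^k\,|d\Psi(\dot x)| .
\]
Away from the zeros of $W$, the function $\chi=\dot\Phi\Phi^{-1}$ satisfies
(\ref{eq-chi}), and $d\chi=\Phi\dot B\Phi^{-1}$. We may make $\chi$ smooth at
the zeros, keeping (\ref{eq-chi}), without changing it on the support of
$\alpha'$. Thus
\[
\langle d\Mon(\dot x),\alpha\rangle
=\int_\Sigma\tr(\Phi\dot B\Phi^{-1}\wedge\alpha').
\]
The bounds above and $\area(C_t)\ll\log N$ give the result.
\end{proof}

\subsection{An auxiliary proposition}
The size $D$ alone does not control the size $a$. It does so together with
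the norm of $\theta$.

\begin{proposition}\label{prop-loj}
Let $Y$ be a smooth locally closed algebraic subvariety of $\cS_\cB$. Then
there is a constant $k$ with the following property. If $x\in Y$ and $L\ge2$
satisfy
\begin{equation}\label{eq-L}
D(x)\le L,\qquad |\theta(\dot x)|\le L\,|d\Psi(\dot x)|
\quad\text{for all }\dot x\in T_xY,
\end{equation}
then $a(x)\le L^k$.
\end{proposition}
\begin{proof}
The pairs $(x,L)$ satisfying (\ref{eq-L}) form a definable set. By
lemma~\ref{lem-loj} it is enough to show that $a$ is bounded when $L$ is
fixed.

Suppose that it is not. By definable choice there is a smooth definable arc
$x(s)$ in $Y$ on which (\ref{eq-L}) holds and $a(x(s))\to\infty$ as
$s\to\infty$. The arc $\Psi(x(s))$ stays in a compact set. After passing to a
tail it has finite length, and it converges to a point $(b_0,W_0,U_0)$ with
$W_0\ne0$. By (\ref{eq-L}), $\int|\theta(\dot x)|\,ds<\infty$.

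Lift the arc to $\cS$. Then $t(s)$ has finite length and converges. Choose a
base point $z_0$, and loops generating $\Pi$, which avoid the zeros of $W_0$.
Normalize the solutions by $\Phi(z_0)=1$. By (\ref{eq-B}), the monodromy along
these loops is a smooth function of $(b,W,U)$ near the limit point. Hence for
every $\gamma\in\Pi$ the path of monodromies $\rho_s(\gamma)$ has finite
length and converges.

Let $\psi\ge0$ be a smooth function with compact support on $\tilde\Sigma$ such
that $\sum_\gamma\psi(\gamma^{-1}z)=1$. Let $H_s(z)$ be the positive multiple
of determinant one of
\[
\sum_\gamma\psi(\gamma^{-1}z)
\bigl(\rho_s(\gamma)\rho_s(\gamma)^\dagger\bigr)^{-1},
\]
and put
$\chi_s(z)=\sum_\gamma\psi(\gamma^{-1}z)\dot\rho_s(\gamma)\rho_s(\gamma)^{-1}$.
Then $H_s$ is equivariant and $\chi_s$ satisfies (\ref{eq-chi}). On a
fundamental domain only finitely many $\gamma$ occur. So $H_s$ converges
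smoothly, and the right-hand side in lemma~\ref{lem-var} is integrable in $s$.

It follows that $P(F_s^\dagger H_sF_s)$ is bounded. By
lemma~\ref{lem-compact}, suitable conjugates of $A(s)$ converge along a
sequence $s\to\infty$. This contradicts $a(x(s))\to\infty$.
\end{proof}

\subsection{A pluriharmonic function}
\begin{proposition}\label{prop-ph}
Let $c>0$ and $\cT_c=\{t\in\cT:E\le c(\log N+R)\}$. There is a non-negative
pluriharmonic function on $\cT$ whose restriction to $\cT_c$ is proper.
\end{proposition}
\begin{proof}
We begin with an inequality which goes back to Bers \cite{Be}. Fix
$t_0\in\cT$ and consider the quasi-Fuchsian group which uniformizes $C_t$ and
the conjugate of $C_{t_0}$. It depends holomorphically on $t$. Let $\gamma$ be
an essential simple closed curve. Conjugate the corresponding element to
$z\mapsto e^\lambda z$ with $\Re\lambda>0$, where $\lambda=\lambda_\gamma(t)$
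is the increment of $\log z$ along a lift of $\gamma\subset C_t$. Then
$\lambda_\gamma$ is holomorphic, and
\[
h_\gamma=2\pi\,\Re(1/\lambda_\gamma)
\]
is positive and pluriharmonic. An annulus in $C_t$ with core $\gamma$ embeds
in the torus $\C/\langle2\pi i,\lambda\rangle$, with core in the class of
$\lambda$. By the length--area inequality its modulus is at most
$2\pi\Re\lambda/|\lambda|^2=h_\gamma(t)$. Also
$h_\gamma(t_0)=2\pi/\ell_0(\gamma)$, where $\ell_0$ denotes hyperbolic length
on $C_{t_0}$.

Let $\ell_\rho(\gamma)$ be the translation length of $\rho(\gamma)$. If $\rho$
is geometrically finite, put $d(\gamma)=0$. If $\rho$ is a fibre, let
$d(\gamma)$ be the distance from $o$ to the closed geodesic $\gamma^*$ of $M$
in the class of $\gamma$. In the second case $\ell_\rho(\gamma)\gg1$. So, by
projection to the axis, a loop homotopic to $\gamma^*$ which stays at distance
at least $s$ from $\gamma^*$ has length $\gg e^s$.

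Now let $t\in\cT_c$. By lemma~\ref{lem-curves}, $C_t$ contains an essential
annulus of modulus $m\gg\log N$. Let $\gamma$ be its core. By the
Cauchy--Schwarz inequality, $f_t$ maps one of the circles of this annulus to a
loop of length at most $\sqrt{2E/m}$. We claim that
\[
R\ll1+d(\gamma)+\sqrt{E\log N}.
\]
In the geometrically finite case, $f_t(C_t)$ is not contained in a cusp and so
meets a fixed compact set. In the fibre case, our loop comes within distance
$\ll1+\sqrt E$ of $\gamma^*$, and $\gamma^*$ has length $\ll\sqrt E$. In both
cases the claim follows from the diameter bound of lemma~\ref{lem-harm}.

Combining the claim with the definition of $\cT_c$ we obtain
\begin{equation}\label{eq-ER}
E+R\ll\log N+d(\gamma).
\end{equation}
Hence $\ell_\rho(\gamma)^2\le2E/m\le c_1(1+d(\gamma))$ for a constant $c_1$.
Let $\cG$ be the set of all essential simple closed curves with
$\ell_\rho(\gamma)^2\le c_1(1+d(\gamma))$, and put
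\[
h=\sum_{\gamma\in\cG}(1+d(\gamma))\,h_\gamma .
\]

If $\rho$ is geometrically finite, then $\cG$ is finite. Indeed, $M$ has only
finitely many closed geodesics of bounded length and finitely many primitive
parabolic classes.

If $\rho$ is a fibre, the ball of radius $s\ge1$ about $o$ is covered by
$\ll s$ unit balls, and the injectivity radius of $M$ is bounded below. So this
ball meets $\ll se^{2\ell}$ closed geodesics of length at most $\ell$. Thus
$\cG$ has $\ll se^{k\sqrt s}$ elements with $d(\gamma)\le s$. As $f_{t_0}$ is
Lipschitz and has compact image, $\ell_0(\gamma)\gg e^{d(\gamma)}$. Therefore
$h(t_0)\ll\sum_{s\ge1}s^2e^{k\sqrt s-s}<\infty$. By Harnack's theorem $h$ is
pluriharmonic on $\cT$.

For $t\in\cT_c$ and $\gamma$ as above, (\ref{eq-ER}) gives
\[
h(t)\ge(1+d(\gamma))\,m\gg E+R+\log N .
\]
It remains to see that a sequence $t_j$ on which $E$, $R$ and $N$ are bounded
has a convergent subsequence. Since $N$ is bounded, we may write
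$t_j=\sigma_jt_j'$ with mapping classes $\sigma_j$ and with $t'_j$ in a compact
set. Regarded as maps on $C_{t'_j}$, the $f_{t_j}$ are uniformly Lipschitz and
take values in a compact subset of $M$. So they fall into finitely many
homotopy classes. Since they are homotopy equivalences, only finitely many
$\sigma_j$ occur.
\end{proof}

\subsection{Proof of theorem~\ref{thm-main}}
\begin{proof}
Let $Z$ be an irreducible component of the analytic set $\Mon^{-1}(\rho)$. It
is $G$-invariant, because $G$ is connected. It suffices to show that the
projection $t:Z\to\cT$ is constant.

The Zariski closure of the image of $Z$ in $\cS_\cB$ is irreducible. Let $Y$ be
the set of its smooth points at which the restriction of $d\Mon$ to the
tangent space has maximal rank. By lemma~\ref{lem-theta}, $Y$ is Zariski open
in this closure. Let $\tilde Y$ be its preimage in $\cS$ and put
$Z^0=Z\cap\tilde Y$. Then $Z^0$ is the complement of a proper analytic subset
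of $Z$. So it is connected and dense in $Z$. It is also $G$-invariant.

On $\tilde Y$ the map $\Mon$ has constant rank. Locally it is therefore a
submersion onto a submanifold of the character variety. By
lemma~\ref{lem-theta}, $\theta|_{\tilde Y}$ is locally the pull-back of a
one-form on this submanifold. All points of $Z^0$ are mapped to $\rho$. Hence
the subspace $d\Mon(T_x\tilde Y)$ of $H^1(\Sigma,\ad\rho)$, and the linear form
induced on it by $\theta$, are locally constant in $x\in Z^0$. So they are
constant. Extending the linear form and using the pairing, we obtain
{\em one class $\alpha$ such that}
\[
\theta(\dot x)=\langle d\Mon(\dot x),\alpha\rangle
\qquad\text{for all }x\in Z^0,\ \dot x\in T_x\tilde Y .
\]

By lemmas~\ref{lem-wronski} and~\ref{lem-dmon}, every normalized $x\in Z^0$
satisfies (\ref{eq-L}) with $L=Q^k$. Prop.~\ref{prop-loj} gives $a(x)\le Q^k$.
By invariance this holds on all of $Z^0$. Lemma~\ref{lem-wronski} now yields
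$P\ll\log Q$ on $Z^0$, and by continuity on $Z$.

On the other hand, $E=P+V+\text{const}$ on $Z$ by cor.~\ref{cor-cons}, and
$|V|\ll R$. Thus
\[
E\ll\log N+\log(2+E)+R .
\]
The term $\log(2+E)$ can be absorbed. We conclude that $t(Z)\subset\cT_c$ for
some $c$.

Next, $t(Z)$ is closed in $\cT$. For let $x_j\in Z$ be such that $t(x_j)$
converges. By cor.~\ref{cor-cons}, $P(x_j)$ is bounded. By
lemma~\ref{lem-compact}, a subsequence of suitable conjugates of the $x_j$
converges to a system with monodromy $\rho$. This system is irreducible, and
it lies in $Z$ because $Z$ is closed in $\cS$.

Let $h$ be the function of prop.~\ref{prop-ph}. It attains its minimum on the
closed subset $t(Z)$ of $\cT_c$. So the pluriharmonic function $h\circ t$
attains its minimum on the irreducible space $Z$, and is constant. By
properness $t(Z)$ is compact. Finally, $\cT$ is a domain in $\C^{3g-3}$. The
maximum principle, applied to the coordinates, shows that $t$ is constant on
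$Z$.
\end{proof}

\section{Curves of higher genus in $SL_2(\C)/\Gamma$}
Let $\Gamma\subset G$ be a lattice, not necessarily cocompact or torsion-free,
and let $X=G/\Gamma$. Then $\pi_1(X)=\Gamma$.

\begin{definition}
A holomorphic map $\varphi:C\to X$ from a compact Riemann surface of genus at
least two is {\em essential} if it is injective on fundamental groups. Two
such maps $\varphi,\varphi'$ are {\em translates} if
$\varphi'\circ\iota=h\cdot\varphi$ for some $h\in G$ and some isomorphism
$\iota:C\to C'$.
\end{definition}

\begin{theorem}\label{thm-curves}
Let $\Gamma$ be a lattice in $SL_2(\C)$.

Then in every holomorphic family of essential maps $\varphi_s:C_s\to X$ over a
connected base, all members are translates of each other. Up to translation
there are only countably many essential maps to $X$.
\end{theorem}
\begin{proof}
Inversion identifies $X$ with $\Gamma\backslash G$. An essential map then lifts
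to a holomorphic map $F:\tilde C\to G$ which is equivariant for an injective
homomorphism $\rho:\Pi\to\Gamma$. Thus $F$ is a solution of the system
$A=F^{-1}dF$. Translating the map amounts to moving the system in its
$G$-orbit.

We apply the tameness theorem of Bonahon \cite{Bo} and the covering theorem of
Thurston and Canary \cite{Ca} to a torsion-free subgroup of finite index in
$\Gamma$. They say that a closed surface subgroup of the fundamental group of a
hyperbolic $3$-manifold of finite volume is geometrically finite or a virtual
fibre. So thm.~\ref{thm-main} applies to $\rho$.

Locally on the base, a family of essential maps gives a continuous map to
$\Mon^{-1}(\rho)$ for a fixed $\rho$. Its image lies in one $G$-orbit. This
proves the first assertion. The second follows, since there are only countably
many pairs $(g,\rho)$, and the analytic set $\Mon^{-1}(\rho)$ has only
countably many components.
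\end{proof}

\begin{corollary}\label{cor-dense}
Let $\Gamma$ be cocompact and $g$ sufficiently large. Consider the irreducible
curves in $X$ whose normalization has genus $g$ and is essential.

Then these normalizations form a countable dense subset of $\mathcal M_g$.
\end{corollary}
\begin{proof}
Countability follows from thm.~\ref{thm-curves}. By \cite{LM}, Thm.~1.2 and the
remark following it, the Riemann surfaces admitting an essential map to $X$ are
dense in $\mathcal M_g$.

An essential map $C\to X$ factors through the normalization $C'$ of its image,
and $\pi_1(C)$ embeds in $\pi_1(C')$ with finite index. The corresponding
covering of $C'$ has genus $g$. By the Riemann--Hurwitz formula it is
isomorphic to $C$. So $C\to C'$ is unramified. The curves which are non-trivial
unramified coverings lie in a proper closed subvariety of $\mathcal M_g$, and
discarding them does not affect density.
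\end{proof}

\begin{remark}
The proof of thm.~\ref{thm-main} uses that $\rho$ is faithful. Without this, a
class in $H^1(\Sigma,\ad\rho)$ need not extend to $M$, and $E+R+\log N$ need
not be proper on $\cT$. For curves which are not essential, countability
remains open.
\end{remark}

\section{The monodromy map over quasi-Fuchsian space}
Let $\mathcal{QF}$ be the open subset of the character variety formed by the
quasi-Fuchsian representations. Both $\cS/G$ and $\mathcal{QF}$ are complex
manifolds of dimension $6g-6$ (see \cite{CDHL}).

\begin{corollary}\label{cor-qf}
For every $g\ge2$ the map $\Mon^{-1}(\mathcal{QF})/G\to\mathcal{QF}$ is open
and surjective, and has discrete fibres. In particular, locally on the source
it is a finite branched covering.
\end{corollary}
\begin{proof}
The fibres are discrete by thm.~\ref{thm-main}. A holomorphic map with discrete
fibres between manifolds of the same dimension is open and locally finite.
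Surjectivity is contained in \cite{LM}, Thm.~1.1, which states that every
discrete faithful representation is the monodromy of a system.
\end{proof}

For $g=2$ this map is unramified by \cite{CDHL}. In higher genus it is not,
so that thm.~\ref{thm-main} cannot be proved by a first order calculation.

\begin{proposition}\label{prop-ram}
For every $g\ge3$ there is a point at which the differential of the map of
cor.~\ref{cor-qf} has a kernel of dimension at least $g-2$.
\end{proposition}
\begin{proof}
Take a system of genus two with quasi-Fuchsian monodromy, and pull it back by
an unramified covering of degree $g-1$. We obtain a system $A$ with
quasi-Fuchsian monodromy on a curve $C$ of genus $g$. Its entries span a plane
$S\subset H^0(C,\Omega^1)$. The multiplication map
\[
S\otimes H^0(C,\Omega^1)\to H^0(C,(\Omega^1)^{\otimes2})
\]
annihilates $\bigwedge^2S$, and so has rank at most $2g-1$. By Serre duality,
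the classes $\mu\in H^1(C,T_C)$ for which $\mu A$ is $\bar\partial$-exact form
a space of dimension at least $3g-3-(2g-1)=g-2$.

For such a $\mu$, solve $\xi_{\bar z}=\mu A$ and put $\dot A=d_A\xi$. This form
is $d_A$-closed and has $(0,1)$-part $\mu A\,d\bar z$. So it defines a tangent
vector to $\cS$ lying over $\mu$. Since it is $d_A$-exact, this vector is
annihilated by $d\Mon$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} L.~Bers: On boundaries of Teichm\"uller spaces and on Kleinian
groups I. Ann. of Math. 91 (1970).
\bibitem{BD} I.~Biswas, S.~Dumitrescu: The monodromy map from differential
systems to character variety is generically immersive. arXiv:2002.05927.
\bibitem{BDHH} I.~Biswas, S.~Dumitrescu, L.~Heller, S.~Heller: On the existence
of holomorphic curves in compact quotients of $SL(2,\C)$. arXiv:2112.03131.
\bibitem{Bo} F.~Bonahon: Bouts des vari\'et\'es hyperboliques de dimension 3.
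Ann. of Math. 124 (1986).
\bibitem{CDHL} G.~Calsamiglia, B.~Deroin, V.~Heu, F.~Loray: The Riemann--Hilbert
mapping for $\slt$-systems over genus two curves. arXiv:1602.02273.
\bibitem{Ca} R.~Canary: A covering theorem for hyperbolic 3-manifolds and its
applications. Topology 35 (1996).
\bibitem{Co} K.~Corlette: Flat $G$-bundles with canonical metrics.
J. Differential Geom. 28 (1988).
\bibitem{D1} S.~Donaldson: Anti self-dual Yang--Mills connections over complex
algebraic surfaces and stable vector bundles. Proc. London Math. Soc. 50 (1985).
\bibitem{D2} S.~Donaldson: Twisted harmonic maps and the self-duality equations.
Proc. London Math. Soc. 55 (1987).
\bibitem{DM} L.~van den Dries, C.~Miller: Geometric categories and o-minimal
structures. Duke Math. J. 84 (1996).
\bibitem{EL} J.~Eells, L.~Lemaire: Deformations of metrics and associated
harmonic maps. Proc. Indian Acad. Sci. Math. Sci. 90 (1981).
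\bibitem{Ga} K.~Gawedzki: Non-compact WZW conformal field theories.
arXiv:hep-th/9110076.
\bibitem{Go} W.~Goldman: The symplectic nature of fundamental groups of
surfaces. Adv. Math. 54 (1984).
\bibitem{GKR} C.~Guillarmou, A.~Kupiainen, R.~Rhodes: Probabilistic construction
of the $\Hy^3$-Wess--Zumino--Witten conformal field theory and correspondence
with Liouville theory. arXiv:2502.16341.
\bibitem{HM} A.~Huckleberry, G.~Margulis: Invariant analytic hypersurfaces.
Invent. Math. 71 (1983).
\bibitem{HW} A.~Huckleberry, J.~Winkelmann: Subvarieties of parallelizable
manifolds. Math. Ann. 295 (1993).
\bibitem{dJ} A.~J.~de Jong: Smoothness, semi-stability and alterations.
Publ. Math. IH\'ES 83 (1996).
\bibitem{LM} Y.~Lin, V.~Markovi\'c: Holomorphic curves in compact quotients of
$SL(2,\C)$. arXiv:2605.24943.
\bibitem{Mi} Y.~Minsky: Harmonic maps into hyperbolic 3-manifolds.
Trans. Amer. Math. Soc. 332 (1992).
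\bibitem{Si} C.~Simpson: Moduli of representations of the fundamental group of a
smooth projective variety II. Publ. Math. IH\'ES 80 (1994).
\bibitem{Win} J.~Winkelmann: On elliptic curves in $SL_2(\C)/\Gamma$, Schanuel's
conjecture and geodesic lengths. arXiv:math/0204195.
\end{thebibliography}
\end{document}
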